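\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Restriction bounds on Veech surfaces]{Uniform $L^2$ restriction bounds for eigenfunctions of regular polygons and Veech surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalized eigenfunctions of a regular polygon, and of any other lattice polygon or Veech surface, are uniformly bounded in $L^2$ on every curved arc avoiding the vertices. No eigenfunction is excluded. This replaces the general $O(\lambda^{1/6})$ bound by $O(1)$, and carries the Bourgain--Rudnick bound from the flat torus to non-integrable billiards. The matching lower bound holds for almost every arc that meets all periodic cylinders. The main step is an exterior mass estimate along saddle connections.
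\end{abstract}
\maketitle

\section{Introduction}

Let $P\subset\R^2$ be a polygon, and let $u$ solve
\[
-\Delta u=\lambda^2u\ \text{ in }P,\qquad \|u\|_{L^2(P)}=1,
\]
with the Dirichlet or the Neumann boundary condition. If the angles of $P$ are rational multiples of $\pi$, finitely many reflected copies of $P$ glue to a compact translation surface $X$. One calls $X$ a \emph{Veech surface}, and $P$ a \emph{lattice polygon}, if the derivatives of the orientation-preserving affine automorphisms of $X$ form a lattice in $SL_2(\R)$. Examples are all regular polygons and all right triangles with an angle $\pi/n$ \cite{V1,V2}, all polygons built from cells of a square grid \cite{GJ}, and the L-shaped tables of \cite{McM}.

By a \emph{curved arc} we mean a compact smooth arc with nowhere vanishing curvature which avoids the vertices of $P$, or the cone points of $X$. Our main result concerns the Dirichlet data of $u$ on such an arc.

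\begin{theorem}\label{t1}
Let $P$ be a lattice polygon and $H\subset\overline P$ a curved arc. There is a constant $C$ such that every normalized eigenfunction satisfies
\[
\|u\|_{L^2(H)}\le C.
\]
\end{theorem}

On any compact manifold the Neumann data $\lambda^{-1}\partial_\nu u|_H$ are bounded in $L^2$, by Christianson, Hassell and Toth \cite{CHT} and Tataru \cite{Ta}. For Dirichlet data on a surface the general bounds are $O(\lambda^{1/4})$ on geodesics and $O(\lambda^{1/6})$ on curved arcs \cite{BGT}, and both are attained. Nonpositive curvature gives logarithmic gains \cite{BS}. Quantum ergodic restriction theorems \cite{TZ,DZ} give bounded Dirichlet data, but only after a set of eigenfunctions of density zero has been discarded. The equidistribution theorem of Marklof and Rudnick \cite{MR} for rational polygons is also a density one statement, and exceptional eigenfunctions are expected there \cite{BoS}.

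The closest earlier result is that of Bourgain and Rudnick \cite{BR}. They proved uniform upper and lower bounds for all eigenfunctions on curved analytic hypersurfaces of $\mathbb T^2$ and $\mathbb T^3$; see \cite{HR} for a density one result on tori of higher dimension. Their proof starts from the formula for toral eigenfunctions and counts lattice points. There is no such formula for the regular pentagon. To our knowledge, Theorem \ref{t1} is the first uniform bound for the Dirichlet data of all eigenfunctions of a non-integrable billiard.

Odd or even reflection turns an eigenfunction on $P$ into one on $X$, so Theorem \ref{t1} is a special case of the next result.

\begin{theorem}\label{t2}
Let $X$ be a Veech surface. The normalized eigenfunctions of the Friedrichs Laplacian on $X$ satisfy $\|u\|_{L^2(H)}=O(1)$ on every curved arc $H$. On every compact line segment $H$ avoiding the cone points they satisfy $\|u\|_{L^2(H)}=O(\lambda^{1/12})$.
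\end{theorem}

We prove the lower bound only for almost every arc, in the following sense. Let $\gamma:[0,1]\to X$ parametrize a curved arc, with unit normal $\nu$. Fix $\chi_0\in C_c^\infty((-1,1))$ equal to $1$ on $[-3/4,3/4]$. Let $t_{m,i}$ be independent random variables with a common density in $C_c^\infty((-1,1))$, and put
\begin{equation}\label{random}
\gamma_f=\gamma+f\nu,\qquad f(s)=\eps\sum_{m\ge1}\sum_{i=0}^{2^m}2^{-m^2}t_{m,i}\,\chi_0(2^ms-i).
\end{equation}
These curves tend to $\gamma$ in $C^\infty$ as $\eps\to0$. If $H$ is a finite union of curved arcs, let $H_f$ be obtained by perturbing each of them in this way. The perturbations of different arcs need not be independent.

\begin{theorem}\label{t3}
Let $H$ be a finite union of curved arcs in a Veech surface, and suppose that $H$ meets every maximal open cylinder of closed geodesics. If $\eps$ is small enough, then almost surely there are $c,C,\lambda_0>0$ such that
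\[
c\le\|u\|_{L^2(H_f)}\le C
\]
for every normalized eigenfunction with $\lambda\ge\lambda_0$.
\end{theorem}

For example, $H$ may consist of a small circle around each cone point. By unfolding, the theorem also applies to arcs inside a lattice polygon which meet every band of periodic billiard orbits.

Here is the plan of the proof. We write $u$ locally as a sum of about $\lambda^{2/3}$ modulated plane waves, and show that the sup norms of their amplitudes are square summable. To control one amplitude we follow a tube of width $\lambda^{-1/3}$ for a length of order $\lambda^{1/3}$. This works unless the direction is very close to a short periodic direction, in which case we separate variables in the corresponding cylinders. This division of directions is modelled on the Farey dissection behind the exponent $2/3$ in the circle problem. Separation of variables in cylinders was used to study concentration in \cite{BZ,HHM}.

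The difficulty lies with the modes whose frequency along the cylinder exceeds $\lambda$. They form the exterior mass, in the language of \cite{CHT}. They cling to the boundary of the cylinder, and diffraction at the cone points prevents them from being negligible. We bound them by the other modes, using analytic continuation across saddle connections. One possible bound state survives this argument, and we exclude it with M\"oller's theorem on the Hodge structure of Veech surfaces.

\section{Periodic directions and separation of variables}

Let $\Sigma$ be the set of cone points of $X$, and let $X^\circ=X\setminus\Sigma$. If $X$ is a torus, we let $\Sigma$ be one point not on $H$. Eigenfunctions may be complex valued. Near a cone point of angle $2\pi m$, the function $u$ is a series in $J_{|n|/m}(\lambda r)e^{in\theta/m}$. So it is continuous, and $|\nabla u|=O(r^{1/m-1})$ for fixed $\lambda$.

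By elliptic regularity we may take $\lambda$ large. We write
\[
T=\lambda^{1/3},\qquad \jb t=1+|t|.
\]
Constants never depend on $u$, on $\lambda$, or on the direction under consideration.

\subsection{The geometry of periodic directions}

A saddle connection is a straight segment which meets $\Sigma$ exactly in its endpoints. A unit vector $v$ is \emph{periodic} if it is parallel to a saddle connection. The union of the saddle connections parallel to $v$ is a graph, which we call the \emph{spine}. Veech \cite{V1} proved that the spine cuts $X$ into finitely many open cylinders of closed geodesics, and that there are finitely many periodic directions up to affine automorphisms. In any other direction every infinite half-trajectory is dense. See \cite{MT} for these facts.

Let $\ell_v$ be the length of the shortest saddle connection parallel to $v$; thus $\ell_v\ge1/C$. Affine automorphisms preserve areas and ratios of parallel lengths. Therefore, in direction $v$, the number of saddle connections and cylinders is bounded, and
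\begin{equation}\label{geom}
\begin{gathered}
\text{their lengths and circumferences lie in }[\ell_v,C\ell_v],\\
\text{the widths of the cylinders lie in }[(C\ell_v)^{-1},C\ell_v^{-1}].
\end{gathered}
\end{equation}
A saddle connection not parallel to $v$ crosses a whole cylinder. Hence $\ell_v\ell_{v'}|v\wedge v'|\ge1/C$ for $v'\ne\pm v$, as observed by Vorobets \cite{Vo}. Mapping a rectangle to a square by an element of $SL_2(\R)$ and comparing angles, we deduce that
\begin{equation}\label{count}
\#\{v:\ \ell_vv\in\mathcal R\}\le C(1+\operatorname{area}\mathcal R)
\end{equation}
for every rectangle $\mathcal R$ centred at the origin.

Each cylinder has two boundary circles, which are closed paths in the spine. For such a circle $b$ we denote by $\ell_b$ and $w_b$ the circumference and width of its cylinder. We always use $x$ for the coordinate along $v$.

\begin{lemma}\label{cycles}
There is an integer $q\ge1$ with the following property. Let $\Gamma$ be a component of a spine, and let $c$ be a simple cycle in $\Gamma$, with signed length $L(c)=\int_cdx$. Then
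\[
qL(c)=\sum_{b\subset\Gamma}m_b\ell_b,\qquad m_b\in\Z,\quad |m_b|\le C.
\]
\end{lemma}

\begin{proof}
There are finitely many cases up to affine automorphisms. So it suffices to fix one, with $v$ horizontal, and to show that a $\Q$-linear map $\varphi:\R\to\Q$ which kills the $\ell_b$, $b\subset\Gamma$, also kills $L(c)$.

For $t\ge1$ let $X_t$ be $X$ with the vertical coordinate $y$ multiplied by $t$. Let $*_t$ and $\|\cdot\|_t$ be its Hodge star and Hodge norm on $H^1(X;\R)$. We use the following theorem of M\"oller \cite[\S2]{Mo}. The plane spanned by $[dx]$ and $[dy]$ is defined over the trace field of $X$, of degree $d$ say. Its $d$ Galois conjugates form a direct sum $V$, which is defined over $\Q$. This sum is a sub-Hodge structure at every point of the Teichm\"uller disc; in particular $*_tV=V$.

Let $V_0\subset V$ be the smallest subspace defined over $\Q$ which contains $[dy]$. Its elements vanish on horizontal cycles. It lies in the span of the Poincar\'e duals of the core curves of the cylinders. These curves are disjoint, so $V_0$ is isotropic and $V_0\cap *_tV_0=0$. Also $V_0$ meets each of the $d$ conjugate planes nontrivially. Hence $V=V_0\oplus *_tV_0$.

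The class $\beta=\varphi\circ[dx]$ belongs to $V$. Write $\beta=\beta_t+*_t\alpha_t$ with $\alpha_t,\beta_t\in V_0$, and identify $\alpha_t$ with its harmonic representative. Since $\|\alpha_t\|_t^2=\int\alpha_t\wedge\beta$, we have $\|\alpha_t\|_t\le\|\beta\|_t\le C\sqrt t$. On horizontal cycles $\alpha_t$ has no periods, and $*_t\alpha_t$ has the periods of $\beta$. On a cylinder adjacent to $\Gamma$, the holomorphic form $\alpha_t+i{*_t}\alpha_t$ therefore has no constant Fourier mode. The width of the cylinder is of order $t$, so this form is $O(e^{-t/C})$ on the middle circle.

Let $S_t$ be the union of $\Gamma$ and the adjacent open half-cylinders. It retracts to $\Gamma$, so $\alpha_t=dg$ there, and
\[
\int_{S_t}|\alpha_t|^2=\int_{\partial S_t}g\,{*_t\alpha_t}.
\]
On each boundary circle we may subtract a constant from $g$, since $*_t\alpha_t$ has integral zero there. So the right side tends to $0$. The closed forms $*_t\alpha_t$ thus tend to $0$ in $L^2$ on a fixed neighbourhood of $\Gamma$. Their period on $c$ is $\varphi(L(c))$ for every $t$, so this number is $0$.
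\end{proof}

\subsection{A frequency envelope}

The operator $D=-i\nabla$ is globally defined on $X^\circ$. For $\xi\in\R^2$ and $\Psi\in C^3_c(X^\circ)$, set
\[
\|\Psi\|_\xi=\sum_{|\beta|\le3}T^{-|\beta|}\|(D-\xi)^\beta\Psi\|_{L^2},
\qquad E(\xi)=\sup_{\|\Psi\|_\xi\le1}|\langle u,\Psi\rangle|.
\]
Clearly $E\le1$, and
\begin{equation}\label{slow}
E(\xi')\le C\jb{(\xi-\xi')/T}^3E(\xi).
\end{equation}

\begin{lemma}\label{bessel}
If a family $(\xi_i)$ has at most $M$ members in each disc of radius $T$, then $\sum_iE(\xi_i)^2\le CM$.
\end{lemma}

\begin{proof}
For $j=1,2$ we have
\[
(\xi_j-\xi_j')\langle\Psi,\Psi'\rangle=\langle\Psi,(D_j-\xi_j')\Psi'\rangle-\langle(D_j-\xi_j)\Psi,\Psi'\rangle .
\]
Three applications give $|\langle\Psi,\Psi'\rangle|\le C\jb{(\xi-\xi')/T}^{-3}\|\Psi\|_\xi\|\Psi'\|_{\xi'}$. By Schur's test, any functions $\Psi_i$ with $\|\Psi_i\|_{\xi_i}\le1$ have a Gram matrix of norm at most $CM$.
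\end{proof}

\subsection{Modes in a cylinder}

Fix a periodic $v$ with $\ell=\ell_v\le T$, and a boundary circle $b$. Write $w=w_b$, and let $y\in(0,w)$ be the distance from $b$ within its cylinder. Then
\[
u=\sum_{k\in(2\pi/\ell_b)\Z}e^{ikx}\hat u_k(y),\qquad \hat u_k''=(k^2-\lambda^2)\hat u_k.
\]
The numbers $c_k=\hat u_k(0)$ and $n_k=\hat u_k'(0)$ are the Fourier coefficients of $u|_b$ and of $\partial_yu|_b\in L^1$. We suppress their dependence on $b$. Put
\[
\eta_k=(\lambda^2-k^2)_+^{1/2},\qquad \kappa_k=(k^2-\lambda^2)_+^{1/2},\qquad
M_k=\sum_\pm E(kv\pm\eta_kv^\perp).
\]

\begin{lemma}\label{modes}
\begin{enumerate}
\item If $\eta_kw\ge1$, then $\hat u_k$ is a combination of $e^{\pm i\eta_ky}$ with coefficients $O(M_k)$.
\item If $|k^2-\lambda^2|w^2\le1$, then $|\hat u_k|+w|\hat u_k'|\le CM_k$.
\item If $\kappa_kw\ge1$, then $\hat u_k=c_ke^{-\kappa_ky}+g_k\sinh\kappa_ky$, where
\[
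n_k=\kappa_k(g_k-c_k),\qquad |g_k|\le Ce^{-2\kappa_kw/3}M_k.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{geom}, the cylinder has area at least $1/C$, and $1/w\le CT$. The definition of $E$ therefore gives
\[
\Big|\frac1w\int\hat u_k(y)F(y/w)e^{\pm i\eta_ky}\,dy\Big|\le C\|F\|_{C^3}M_k,\qquad F\in C_c^\infty((0,1)).
\]
Let $\varphi_w=w^{-1}\varphi(y/w)$, with $\varphi\in C_c^\infty((3/4,1))$ of integral $1$. If $f$ solves the same equation as $\hat u_k$, their constant Wronskian is
\[
\hat u_k'f-\hat u_kf'=-\int\hat u_k\,(\varphi_w'f+2\varphi_wf')\,dy.
\]
In case (1) take $f=e^{\pm i\eta_ky}$. In case (2) take the solutions with Cauchy data $(1,0)$ and $(0,1/w)$ at $y=0$. In case (3) take $f=e^{-\kappa_ky}$, for which the Wronskian is $\kappa_kg_k$.
\end{proof}

\section{Estimating the exterior mass along saddle connections}

Lemma \ref{modes} says nothing about $c_k$ in case (3). We now fill this gap. Fix $N=20$, and set
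\[
\zeta_k=\ell(k-\lambda),\qquad \cD_v=\lambda^{-10}+\sum_b\sum_k\jb{\zeta_k}^{-N}M_k.
\]
For each $b$, the $\zeta_k$ form an arithmetic progression with step comparable to $1$.

\begin{proposition}\label{exterior}
If $\ell_v\le T$, then $|c_k|\le C\jb{\zeta_k}^{N+2}\cD_v$ for all $b$ and $k$.
\end{proposition}

\begin{proof}
Write $\cD=\cD_v$. We fix a component $\Gamma$ of the spine and consider only circles $b\subset\Gamma$. Let
\[
K=(\lambda/\ell)^{1/2}\ge\ell,\qquad \sigma(\zeta)=\zeta^{1/2}\big(2+\zeta/(\lambda\ell)\big)^{1/2}.
\]
Then $\eta_k+\kappa_k\le CK\jb{\zeta_k}$, and $\kappa_k=K\sigma(\zeta_k)$ for $k>\lambda$. Call a mode \emph{exterior} if $k>\lambda$ and $\kappa_kw_b\ge1$. We have
\begin{equation}\label{data}
\begin{aligned}
|g_k|&\le C\jb{\zeta_k}^N\cD&&\text{for exterior modes},\\
|c_k|+K^{-1}|n_k|&\le C\jb{\zeta_k}^{N+1}\cD&&\text{for all other modes}.
\end{aligned}
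\end{equation}
This is Lemma \ref{modes}, except when $k<-\lambda$ and $\kappa_kw_b\ge1$. In that case the equation for $\hat u_k$ on $[0,1/\kappa_k]$ and the normalization of $u$ give $|c_k|+|n_k|\le Ck^2\le C\jb{\zeta_k}^{12}\lambda^{-10}$. Note also that $\zeta_k\le C$ for non-exterior modes.

Choose $\delta_0\in(0,1)$ smaller than the steps of all the progressions, and let $0<\delta\le\delta_0$. An exterior mode is \emph{high} if $\zeta_k\ge\delta$, and \emph{low} otherwise. Each circle has at most one low mode. Let $A$ and $\rho$ be the largest values of $|c_k|$ and of $\zeta_k$ among the low modes, or $0$ if there are none. Put $\cD'=\cD+\rho A$.

\smallskip
\emph{Step 1: the high modes.} We claim that
\begin{equation}\label{high}
|c_k|\le C_\delta\jb{\zeta_k}^{N+2}\cD'\qquad\text{for high modes}.
\end{equation}
Let $s=x/\ell$ and $z=s+it$. For $t>0$ define
\[
e_b(z)=\sum_{\text{high}}\zeta_kc_ke^{i\zeta_kz},\qquad W_0(t)=t^{-N-3},\qquad W_1(t)=\sigma(1/t)W_0(t),
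\]
and let $\cM=\max_b\sup|e_b(z)|/W_0(t)$. This is finite, because the $c_k$ are bounded. It does not depend on the origins chosen for $x$, and $|e_b|$ is periodic in $s$. Taking Fourier coefficients at height $t=1/\zeta_k$ gives
\begin{equation}\label{coef}
|c_k|\le C\zeta_k^{N+2}\cM\qquad\text{for high modes}.
\end{equation}
So we must show that $\cM\le C_\delta\cD'$, and we may assume $\cD'\le\cM$.

Let $\sigma(D)$ multiply $e^{i\zeta z}$ by $\sigma(\zeta)$. The function $1/\sigma$ is a product of two completely monotone functions. Thus $1/\sigma(\zeta)=\int_0^\infty e^{-r\zeta}h(r)\,dr$ with $h\ge0$, and
\[
\sigma(D)^{-1}F(z)=\int_0^\infty F(z+ir)h(r)\,dr.
\]
From $\int_0^Rh\le e/\sigma(1/R)$ and $\sigma(\zeta/2)\ge\sigma(\zeta)/2$ we get
\[
\int_0^\infty(1+r/t)^{-N-3}h(r)\,dr\le C/\sigma(1/t).
\]
Hence, \emph{on each vertical half-line separately},
\begin{equation}\label{vertical}
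|F|\le W_1\quad\Longrightarrow\quad|\sigma(D)^{-1}F|\le CW_0.
\end{equation}
Since $\sigma(D)^2$ is a differential operator, Cauchy's estimates give $|\sigma(D)^2e_b|\le C\cM\sigma(1/t)^2W_0$. The same integral then shows that $|\sigma(D)e_b|\le C\cM W_1$.

Take a saddle connection in $\Gamma$, parametrized by $s\in I=[0,L]$, where $1\le L\le C$. Let $b,b'$ be the circles on its two sides, with $x$ measured from its initial point. For $t>0$ put
\[
F_0=e_b-e_{b'},\qquad
F_1=-\sum_{b,b'}\sum_{\text{high}}\zeta_kK^{-1}n_ke^{i\zeta_kz}=\sigma(D)(e_b+e_{b'})-G,
\]
where $G=\sum_{b,b'}\sum_{\text{high}}\zeta_k\sigma(\zeta_k)g_ke^{i\zeta_kz}$. By \eqref{data}, $|G|\le C_\delta\cD W_1$. Thus
\begin{equation}\label{upper}
|F_j(s+it)|\le C_\delta\cM W_j(t),\qquad t>0,\quad j=0,1.
\end{equation}

In the interior of $I$ the two traces of $u$ agree, and the two inward normal derivatives add up to zero. Multiply these relations by $e^{-i\lambda x}$ and differentiate in $s$. They then say that the distributional boundary value of $F_j$ on the interior of $I$ equals a series over the modes which are not high. That series has frequencies $\zeta_k\le C$ and coefficients $O(\jb{\zeta_k}^{N+2}\cD')$. It is therefore the boundary value of a function holomorphic in the \emph{lower} half-plane. By the edge of the wedge theorem in one variable, $F_j$ continues holomorphically across the interior of $I$, and
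\begin{equation}\label{lower}
|F_j(s-it)|\le C\cD'W_j(t),\qquad 0<t\le1.
\end{equation}

We deduce that, for every $\eps>0$,
\begin{equation}\label{strip}
|F_j(s+it)|\le(\eps\cM+C_{\eps,\delta}\cD')W_j(t),\qquad s\in I,\quad t>0.
\end{equation}
Suppose first that $t\le1/4$. One of the intervals $[s,s+t]$ and $[s-t,s]$ lies in $I$; say the first. The function $f(z)=F_j(s+tz)/W_j(t)$ is holomorphic in the fixed connected domain
\[
\Omega=\{|z|<3,\ \im z\ne0\}\cup(0,1),
\]
where $|f|\le C_\delta\cM|\im z|^{-N-4}$. Since $\log|f|$ is subharmonic and $\log|\im z|$ is locally integrable, $f$ is $O_\delta(\cM)$ on compact subsets of $\Omega$. By \eqref{lower} it is $O(\cD')$ near $-i$. The three circles theorem along a chain of discs gives $|f(i)|\le C_\delta\cM^{1-\theta}\cD'^{\,\theta}$ for a fixed $\theta>0$, and \eqref{strip} follows. For $1/4\le t\le R$ the same argument applies without rescaling, with constants depending on $R$. For $t\ge R$, \eqref{coef} gives $|F_j|\le C_\delta\cM e^{-\delta t/2}$, which suffices when $R=R(\eps,\delta)$ is large.

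Now $2e_b=F_0+\sigma(D)^{-1}(F_1+G)$, and similarly for $b'$. So \eqref{vertical} and \eqref{strip} give
\[
|e_b(s+it)|\le(C\eps\cM+C_{\eps,\delta}\cD')W_0(t),\qquad s\in I.
\]
Every circle is a union of closed saddle connections. Hence $\cM\le C\eps\cM+C_{\eps,\delta}\cD'$, and \eqref{high} follows.

\smallskip
\emph{Step 2: the low modes.} We claim that, for some $\eps=\eps(\delta)\in(0,\delta)$,
\begin{equation}\label{low}
\rho\le\eps\quad\Longrightarrow\quad A\le\cD/\eps.
\end{equation}
Suppose that $\rho\le\eps$ and $A>\cD/\eps$. Then $\rho>0$ and $\cD'\le2\eps A$. Let $f_b=c_{k_b}e^{ik_bx}$ be the low mode on $b$, or $0$ if there is none. Along a saddle connection, $e^{-i\lambda x}f_b$ varies by $O(\rho A)$. Test the equality of the two traces against $e^{i\lambda x}$ times a bump function of $s$. By \eqref{data} and \eqref{high},
\[
f_b-f_{b'}=O_\delta(\eps A)\quad\text{on a saddle connection with sides }b,b'.
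\]
Going around a vertex $p$ of $\Gamma$, we see that all the values taken at $p$ by the $f_b$ agree up to $O_\delta(\eps A)$. As $\Gamma$ is connected and each $|f_b|$ is constant, these values are $Az_p+O_\delta(\eps A)$ with $|z_p|=1$. In particular, for small $\eps$ every $b$ has a low mode, and so
\begin{equation}\label{res}
e^{i\lambda\ell_b}=e^{i(\lambda-k_b)\ell_b}=1+O(\rho).
\end{equation}

For an edge $e$ of length $L_e$, running in direction $v$ from $p$ to $p'$, we have $z_{p'}=z_pe^{i\lambda L_e}+O_\delta(\eps)$. Thus $e^{i\lambda L(c)}=1+O_\delta(\eps)$ for every simple cycle $c$. By Lemma \ref{cycles} and \eqref{res}, the $q$-th power of this number is $1+O(\rho)$. For small $\eps$ this forces
\[
e^{i\lambda L(c)}=1+O(\rho).
\]
Using a spanning tree, we may now change the $z_p$ by $O_\delta(\eps)$ so that $z_{p'}=z_pe^{i\lambda L_e}(1+\rho_e)$ on every edge, with $\rho_e=O(\rho)$.

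Define $\psi$ on the edge $e$ by $\psi=z_pe^{i\lambda x}(1+\rho_e\chi(x/L_e))$, where $\chi$ is smooth, equal to $0$ near $0$ and to $1$ near $1$. Then $\psi$ is smooth along each circle $b$, also at the vertices. It equals $f_b/A+O_\delta(\eps)$ there, and the $s$-derivatives of $e^{-ik_bx}\psi$ of each positive order are $O(\rho)$. So its Fourier coefficient at $k_b$ is $c_{k_b}/A+O_\delta(\eps)$, and the others are $O(\rho\jb{\zeta_k}^{-2N})$. The normal derivatives cancel on each edge. By \eqref{data} and \eqref{high}, it follows that
\[
0=\sum_b\int_b\partial_yu\,\overline\psi\,dx
=\sum_b\ell_b\Big(-\kappa_{k_b}A\big(1+O_\delta(\eps)\big)+O_\delta(K\rho A)\Big).
\]
All the $\kappa_{k_b}$ are positive, and the largest is at least $K\sqrt\rho$. Hence $\sqrt\rho\le C_\delta\rho$. This is false for $0<\rho\le\eps$ and small $\eps$, which proves \eqref{low}.

\smallskip
\emph{Step 3: the choice of $\delta$.} Let $\delta_{i+1}=\eps(\delta_i)$. Each circle has at most one exterior mode with $\zeta_k<\delta_0$. So for some $i$, at most the number of circles, no exterior mode has $\zeta_k\in[\delta_{i+1},\delta_i)$. Take $\delta=\delta_i$. Then $\rho\le\eps(\delta)$, and \eqref{data}, \eqref{high} and \eqref{low} give the proposition.
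\end{proof}

\section{The Dirichlet estimate: proof of Theorem \ref{t2}}

\subsection{Wave packets}

Fix a flat embedded disc $B(z_0,10r)\subset X^\circ$. Let $\eps_1>0$ be a small constant, and let $\eps_0=\eps_1/20$. Given a unit vector $\omega$, use coordinates $(x,y)$ along $\omega,\omega^\perp$, centred at any point of $B(z_0,3r)$. A \emph{wave packet} in direction $\omega$ is a function
\[
\phi=Te^{i\lambda x}a(x,Ty),\qquad a\in C_c^\infty((-r,r)\times(-\eps_0,\eps_0)),\qquad\|a\|_{C^{10N}}\le1.
\]
Let $n=\lceil T^2\rceil$, and let $\omega_j$ be the unit vector at angle $\vartheta_j=2\pi j/n$, for $j\in\Z/n\Z$. Let $B_j$ be the supremum of $|\langle u,\phi\rangle|$ over all wave packets in direction $\omega_j$.

\begin{proposition}\label{packets}
We have $\sum_jB_j^2\le C$.
\end{proposition}

We first show that a packet can be spread out along its direction.

\begin{lemma}\label{stretch}
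Let $2r\le L\le T$. Suppose that the coordinates extend to an isometric immersion of $[-r,L]\times[-\eps_0/T,\eps_0/T]$ into $X^\circ$. Then
\[
\langle u,\phi\rangle=\iint u\,\overline{\phi_L}\,dx\,dy,\qquad \phi_L=\frac TL\,e^{i\lambda x}a_L(x/L,Ty),
\]
where $\phi_L$ is smooth and supported in that rectangle, and $\|a_L\|_{C^{2N}}\le C$. The same holds with $[-L,r]$ in place of $[-r,L]$.
\end{lemma}

\begin{proof}
Put $Y=Ty$ and $\mathcal L=(2i\lambda)^{-1}(\partial_x^2+T^2\partial_Y^2)$. Then
\[
(\Delta+\lambda^2)(e^{i\lambda x}G)=2i\lambda e^{i\lambda x}(\partial_x+\mathcal L)G.
\]
Solve $\partial_xG_0=a$ and $\partial_xG_{m+1}=-\mathcal LG_m$, with $G_m=0$ for $x\le-r$. Since $T^2/\lambda=1/T$, induction gives
\[
|\partial_x^p\partial_Y^qG_m|\le CT^{-m}\jb x^{(m-p)_+},\qquad p+q+2m\le10N.
\]
For $x\ge r$, the function $G_m$ is a polynomial in $x$ of degree at most $m$. Let $G=\sum_{m\le2N}G_m$, and let $\chi=\chi(x/L)$ be a cutoff equal to $1$ for $x\le L/2$ and to $0$ near $x\ge L$. Take
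\begin{align*}
\phi_L&=\phi-\frac T{2i\lambda}(\Delta+\lambda^2)(e^{i\lambda x}\chi G)\\
&=-Te^{i\lambda x}\big(\chi\mathcal LG_{2N}+[\partial_x+\mathcal L,\chi]G\big).
\end{align*}
The first expression gives the identity. The second gives the bounds, since $L\le T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{packets}]
Say that $\omega$ is \emph{resonant} with a periodic direction $v$ if
\[
\ell_v\le\eps_1T,\qquad|\omega-v|\le(\ell_vT)^{-1}.
\]
If neither rectangle in Lemma \ref{stretch} can be immersed, there is a cone point in the way on each side. The segment between these two points is a saddle connection, whose components along $\omega$ and $\omega^\perp$ are at most $2L$ and $2\eps_0/T$.

\smallskip
\emph{Nonresonant directions.} Suppose that $\omega_j$ is resonant with no $v$, and take $L=\eps_0T$. A saddle connection with the components just described would give a resonance, so one of the rectangles is immersed. It is embedded, because two points with the same image would be joined by a closed geodesic, which again gives a resonance. Thus $\|\phi_L\|_{\lambda\omega_j}\le C$, and $B_j\le CE(\lambda\omega_j)$. By Lemma \ref{bessel}, these $j$ contribute $O(1)$.

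\smallskip
\emph{Resonant directions.} Suppose that $\omega_j$ is resonant with $v$. Write $\ell=\ell_v$, and take $L=\max(2r,\ell/4)$, which is comparable to $\ell$. The two rectangles extend over at most $C/T$ in the direction $v^\perp$. We fix $\eps_1$ so small that, by \eqref{geom}, this is less than half the width of every cylinder.

One of the rectangles is immersed. This is clear if $L=2r$. Otherwise an obstructing saddle connection would be shorter than $\ell$, hence not parallel to $v$, and it could not cross a cylinder.

The spine and the middle circles of the cylinders cut the rectangle into at most two pieces. Each lies in the half-cylinder next to some circle $b$. In the coordinates of that half-cylinder,
\[
\phi_L=\frac TL\,e^{i(\xi_1x+\xi_2y)}\tilde a\Big(\frac{x-x_0}L,T(y-y_0)\Big),\qquad
\xi_1=\lambda\omega_j\cdot v,\quad|\xi_2|=\lambda|\omega_j\wedge v|.
\]
As $LT|\omega_j-v|\le C$, the amplitude $\tilde a$ has bounded support and bounded $C^{2N}$ norm.

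Insert the Fourier series of $u$. Integrate by parts $2N-1$ times in $x$ and once in $y$. In case (1) of Lemma \ref{modes} we use the explicit exponentials. In cases (2) and (3) we have $\eta_k\le CT$, and the supremum and total variation of $\hat u_k$ on $[0,w_b/2]$ are $O(M_k+|c_k|)$. The result is
\[
B_j\le C\sum_{b,k}\jb{\ell(k-\xi_1)}^{1-2N}\jb{(|\xi_2|-\eta_k)/T}^{-1}(M_k+|c_k|).
\]
For $|k|>\lambda$ we have $\ell|k-\xi_1|\ge|\zeta_k|/2$. By Proposition \ref{exterior}, these terms add up to at most $C\jb{\xi_2/T}^{-1}\cD_v$. For $|k|\le\lambda$ we have $|c_k|\le CM_k$. Moreover $\ell(\lambda-\xi_1)\le T/\ell$, so that $\jb{\ell\zeta_k/T}\le C\jb{\ell(k-\xi_1)}$.

Now apply the Cauchy--Schwarz inequality and sum over the $\omega_j$ resonant with $v$. The numbers $\lambda\omega_j\wedge v$ are separated by $T/C$. We estimate $\cD_v^2$ by Cauchy--Schwarz as well, noting from \eqref{slow} that $M_k\le C\jb{\zeta_k}^3E(\lambda v)$ for $|k|>\lambda$. This gives
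\begin{equation}\label{onev}
\sum_{\omega_j\text{ resonant with }v}B_j^2
\le C\Big(\lambda^{-20}+E(\lambda v)^2+\sum_b\sum_{|k|\le\lambda}\jb{\ell_v\zeta_k/T}^{-N}M_k^2\Big).
\end{equation}

It remains to sum over $v$ with $\ell_v\le T$. By \eqref{count} there are $O(T^2)$ of these. For $R\ge1$, consider the family of all frequencies $\lambda v$ and $kv\pm\eta_kv^\perp$ with $|k|\le\lambda$ and $|\zeta_k|\le RT/\ell_v$. Such a frequency $\xi$ has length $\lambda$, and
\[
|\xi/\lambda-v|\le\sqrt{2R}\,(\ell_vT)^{-1}.
\]
Suppose that $\xi$ lies in a given disc of radius $T$. Then $\ell_vv$ lies in a fixed centred rectangle with sides $2T$ and $C\sqrt R/T$, so there are $O(\sqrt R)$ choices of $v$ by \eqref{count}. For each of them, $k=\xi\cdot v$ lies in an interval of length $C\sqrt R/\ell_v$, which leaves $O(\sqrt R)$ choices of $(b,k)$. By Lemma \ref{bessel}, the sum of $E(\xi)^2$ over the family is $O(R)$. So the sum of \eqref{onev} over $v$ is at most $C+C\sum_{R\text{ dyadic}}R^{1-N}$, which is bounded.
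\end{proof}

\subsection{A local plane wave expansion}

\begin{corollary}\label{expansion}
On $B(z_0,r)$ we have $u=\sum_ju_j$, where $u_j=e^{i\lambda\omega_j\cdot z}a_j(z)$ depends linearly on $u$, solves $(\Delta+\lambda^2)u_j=0$, and satisfies
\[
|(\omega_j\cdot\nabla)^p(\omega_j^\perp\cdot\nabla)^qa_j|\le C_{p,q}T^qB_j\qquad\text{for all }p,q.
\]
\end{corollary}

\begin{proof}
Let $\chi\ge0$ be a nonzero radial bump function supported in $B(0,r)$. The mean of $u$ over a circle of radius $t$ is $J_0(\lambda t)$ times its value at the centre. Also $\lambda\int\chi(z)J_0(\lambda|z|)^2dz$ tends to a positive limit. So $u=\mathcal K*u$ on $B(z_0,r)$, where
\[
\mathcal K(z)=c_\lambda\lambda\,\chi(z)\int_{S^1}e^{i\lambda\omega\cdot z}\,d\omega
\]
and $c_\lambda$ is bounded. Split the integral by a smooth partition of unity, at scale $T^{-2}$, centred at the $\omega_j$. This gives $\mathcal K=\sum\mathcal K_j$. In coordinates along $\omega_j,\omega_j^\perp$, rescaling the angle shows that $\mathcal K_j=Te^{i\lambda x}b_j(x,Ty)$. Here $b_j$ is bounded in the Schwartz space and supported in $|x|<r$. Put $u_j=\mathcal K_j*u$. Derivatives of $a_j$ fall on $b_j$. Cutting $b_j$ and its derivatives into pieces of length $\eps_0$ in the second variable, we obtain rapidly convergent sums of pairings of $u$ with wave packets.
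\end{proof}

\subsection{Restriction to a curve}

We may assume that $H$ is short and lies in $B(z_0,r)$. Extend it slightly, and parametrize it by arclength as $\gamma(s)$, with tangent at angle $\tau(s)$. Let $\psi\ge0$ be a smooth cutoff equal to $1$ on the original arc.

Suppose first that $H$ is curved, so that $|\tau'|\ge1/C$. Take a smooth partition of unity on the circle with a bounded number of functions $\chi_\theta$ for each $\theta=2^m/T\le1$, $m\ge0$. Each $\chi_\theta$ is adapted to an arc of length $O(\theta)$. On this arc $|\sin|$ is comparable to $\theta$, except that for $\theta=1/T$ we only require $|\sin|\le C\theta$. Then $u\circ\gamma$ is the sum of the functions
\[
U_\theta(s)=\sum_j\chi_\theta(\vartheta_j-\tau(s))\,u_j(\gamma(s)).
\]
By the curvature assumption, each term is supported in an interval of length $O(\theta)$.

For $\theta=1/T$ there are $O(T)$ nonzero terms at each $s$. The Cauchy--Schwarz inequality and Proposition \ref{packets} give $\int\psi|U_\theta|^2\le C\sum B_j^2\le C$.

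For larger $\theta$, expand $\int\psi|U_\theta|^2=\sum_{j,j'}I_{jj'}$. The phase $\Phi=\lambda(\omega_j-\omega_{j'})\cdot\gamma$ of $I_{jj'}$ satisfies
\[
|\Phi'|=\lambda|\cos(\vartheta_j-\tau)-\cos(\vartheta_{j'}-\tau)|\ge T\theta|j-j'|/C,
\]
and its higher derivatives are $O(T|j-j'|)$. Here $|j-j'|$ is the distance in $\Z/n\Z$. On the support we have $|\omega_j^\perp\cdot\gamma'|\le C\theta$. Put $\Lambda=\theta^{-1}+T\theta$, and note that $\Lambda^2\ge T$. By Corollary \ref{expansion}, the $p$-th derivative of the amplitude is $O(\Lambda^pB_jB_{j'})$. Three integrations by parts give
\begin{equation}\label{offdiag}
|I_{jj'}|\le C\theta B_jB_{j'}\jb{T\theta|j-j'|/\Lambda}^{-3}.
\end{equation}
By Schur's test and Proposition \ref{packets},
\[
\int\psi|U_\theta|^2\le C\theta\Big(1+\frac\Lambda{T\theta}\Big)\le C\Big(\theta+\frac1{T\theta}\Big).
\]
The square roots of these bounds have a bounded sum over dyadic $\theta\in[1/T,1]$. Hence $\|u\|_{L^2(H)}\le C$.

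If $H$ is a segment, $\tau$ is constant, and we run the partition down to $\theta=\lambda^{-1/2}$. The last piece has $O(\lambda^{1/6})$ terms, so its squared norm is $O(\lambda^{1/6})$. For the other pieces the supports have length $O(1)$, and we may take $\Lambda=1+T\theta$. This gives $\int\psi|U_\theta|^2\le C(1+(T\theta)^{-1})$. Summing square roots, we obtain $O(\lambda^{1/12})$. This proves Theorems \ref{t2} and \ref{t1}. \qed

\section{Lower bounds: proof of Theorem \ref{t3}}

Any sequence of normalized eigenfunctions with $\lambda\to\infty$ has a subsequence with a semiclassical measure $\mu$ on $X^\circ\times S^1$. It is invariant under the straight line flow wherever that flow is defined \cite[Chapter 5]{Zw}.

In the setting of Corollary \ref{expansion}, put $u[p]=\sum_jp(\omega_j)u_j$ for $p\in C^\infty(S^1)$. For a fixed smooth $g\ge0$ supported in $B(z_0,r)$, integration by parts gives
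\[
\Big|\int g\,u_j\overline{u_{j'}}\Big|\le CB_jB_{j'}\jb{j-j'}^{-2}\Big(\int g+o(1)\Big).
\]
So the projection of $\mu$ to $X^\circ$ is absolutely continuous, and $\|u[p]\|_{L^2_{\rm loc}}\le C\sup|p|$. For polynomials $p$, Corollary \ref{expansion} gives $u[p]-p(D/\lambda)u\to0$ in $L^2_{\rm loc}$. By approximation, $u[p]$ has semiclassical measure $|p|^2\mu$ for every $p$.

\begin{lemma}\label{support}
The semiclassical measures form a weakly compact set of probability measures. If $H$ is as in Theorem \ref{t3}, the support of each of them contains a vector transversal to an arc of $H$ at an interior point.
\end{lemma}

\begin{proof}
Let $r$ now be the distance to a cone point. Apply the Rellich identity
\[
\int\operatorname{Hess}\Phi(\nabla u,\nabla\bar u)=\frac14\int(\Delta^2\Phi)|u|^2
\]
to $\Phi=\chi(r)\sqrt{\delta^2+r^2}$, where $\chi$ is a cutoff equal to $1$ near $0$. There is no boundary term at $r=0$, by the local form of $u$. We get $\limsup\lambda^{-2}\int_{r<\delta}|\nabla u|^2\le C\delta$. Since $\Delta|u|^2=2|\nabla u|^2-2\lambda^2|u|^2$, also $\limsup\int_{r<\delta/2}|u|^2\le C\delta$. This uniform tightness proves the first assertion.

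Suppose that $\supp\mu$ contains no such vector. In a nonperiodic direction every trajectory has a dense half, and so crosses $H$ transversally. Thus $\mu$ is carried by the countably many periodic directions. It gives no mass to their spines, which have area zero.

Fix an open cylinder $Z$ in direction $v$. By hypothesis $H$ crosses some closed subcylinder $Z'$ transversally, so $\mu(Z'\times\{v\})=0$. Let $Z''\subset Z$ be any closed subcylinder, and let $I',I''\subset(0,w)$ be the corresponding intervals. For each $\delta>0$, all solutions of $f''=af$ with $a\in\R$ satisfy
\[
\|f\|^2_{L^2(I'')}\le\delta\|f\|^2_{L^2(0,w)}+C_\delta\|f\|^2_{L^2(I')}.
\]
Indeed, the first term suffices when $a$ is large and positive, and the second when $a$ is bounded above. Apply this to each $\hat u_k$, and sum with weights $\chi((k/\lambda-1)/\delta')^2$, where $0\le\chi\le1$ is a bump function with $\chi(0)=1$. Let $\lambda\to\infty$, then $\delta'\to0$, then $\delta\to0$. We obtain $\mu(Z''\times\{v\})=0$. Hence $\mu=0$, a contradiction.
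\end{proof}

Take an interior point $z_0=\gamma(s_0)$ of an arc of $H$, and a direction $\omega_+$ transversal to it. Let $\omega_-$ be the reflection of $\omega_+$ in the tangent line. Choose cutoffs $p_\pm$ equal to $1$ near $\omega_\pm$, supported in small disjoint arcs of transversal directions. Choose bump functions $p\ge0$ at $\omega_+$ and $\psi\ge0$ at $s_0$, with $p_+=1$ on $\supp p$.

If the supports of $p$ and $\psi$ and the number $\eps$ in \eqref{random} are small, then two things hold for every $f$ and every $s\in\supp\psi$. The directions in $\supp p_\pm$ are uniformly transversal to $\gamma_f$, and
\[
|(\omega-\omega')\cdot\gamma_f'(s)|\ge1/C,\qquad \omega\in\supp p,\quad\omega'\in\supp(1-p_+-p_-).
\]
Write $(F,G)_f=\int\psi\,(F\overline G)\circ\gamma_f\,ds$. Then, uniformly in $u$,
\begin{equation}\label{split}
(u,u[p^2])_f=(u[p],u[p])_f+Q_f(u)+o(1),\qquad Q_f(u)=(u[p_-],u[p^2])_f.
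\end{equation}
Indeed, $u[1-p_+-p_-]$ contributes $O(\lambda^{-\infty})$ by nonstationary phase. To compare $(u[p_+],u[p^2])_f$ with $(u[p],u[p])_f$, use \eqref{offdiag} with $\theta$ of order $1$, together with
\[
p_+(\omega_j)p(\omega_{j'})^2-p(\omega_j)p(\omega_{j'})=O(T^{-2}|j-j'|).
\]
The term $Q_f$ is the interference between waves crossing the arc from its two sides. It is the only place where randomness is used.

\begin{lemma}\label{interference}
Almost surely, $Q_f(u)\to0$ as $\lambda\to\infty$, uniformly over normalized eigenfunctions.
\end{lemma}

\begin{proof}
View $Q_f$ as a matrix on the eigenspace, whose dimension is $O(\lambda^2)$. Choose $m$ with $2^m$ comparable to $(\log\lambda)^2$, and condition on all $t_{m',i}$ with $m'\ne m$.

The conditional expectation of $Q_f$ is $O(\lambda^{-\infty})$. To see this, split $\psi$ into pieces on each of which some $\chi_0(2^ms-i)$ equals $1$. Integrate first in $s$ and $t_{m,i}$, and take $\gamma_f(s)$ as the new variable. We get the integral of $u[p_-]\overline{u[p^2]}$ against a smooth compactly supported density in the plane. Its derivatives of each order are $\lambda^{o(1)}$, because $2^{m^2}=\lambda^{o(1)}$. Every product $u_j\overline{u_{j'}}$ that occurs has a phase with gradient at least $\lambda/C$, so integration by parts gives the claim.

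Next, insert into \eqref{offdiag}, with $\theta$ of order $1$, a cutoff to an interval of length $O(2^{-m})$. It shows that $u[p_-]$ and $u[p^2]$ have squared $L^2$ norm $O(2^{-m})$ on the corresponding piece of $\gamma_f$. So changing one $t_{m,i}$ changes $Q_f$ by $O(2^{-m})$ in norm.

The matrix bounded differences inequality \cite[Corollary 7.5]{Tr} says the following. If a Hermitian $d\times d$ matrix depends on $n$ independent variables, and changing one variable changes it by at most $a$ in norm, then it is at distance at least $\delta$ from its mean with probability at most $2d\exp(-\delta^2/(8na^2))$. Applying this to the Hermitian and skew-Hermitian parts of $Q_f$, we get
\[
\mathbb P(\|Q_f\|>\delta)\le C\lambda^2\exp(-\delta^2(\log\lambda)^2/C)
\]
for large $\lambda$. This is summable over the spectrum for each $\delta>0$, and the Borel--Cantelli lemma applies.
\end{proof}

Choose an open neighbourhood $O$ of $(z_0,\omega_+)$ with the following property for small $\eps$. Each trajectory through $O$ has $p(\omega)>0$ and crosses $\gamma_f$, near $z_0$, at a point where $\psi>0$. By Lemma \ref{support}, every semiclassical measure charges one such set $O$. The condition $\mu(O)>0$ is weakly open, so finitely many sets $O$ suffice. Fix $\eps$ small enough for all of them, and fix $f$ for which Lemma \ref{interference} holds for all of them.

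Suppose that $\|u\|_{L^2(H_f)}\to0$ along a sequence with semiclassical measure $\mu$. Since $u[p^2]$ is bounded in $L^2$ on the arc, \eqref{split} gives $(U,U)_f\to0$ for $U=u[p]$. The current $J=\lambda^{-1}\im(\overline U\nabla U)$ is divergence free, and $\lambda^{-1}\nabla U$ is bounded in $L^2$ on the arc, again by \eqref{offdiag}. Let $g\ge0$ be a test function near $z_0$ whose support meets $\gamma_f$ only where $\psi>0$. Let $\Omega_-$ be one side of $\gamma_f$. Then $\int_{\Omega_-}\nabla g\cdot J\to0$ by the divergence theorem. As $\mu$ does not charge $\gamma_f$, we get
\[
\int_{\Omega_-\times S^1}(\omega\cdot\nabla g)\,p(\omega)^2\,d\mu=0.
\]
By invariance, $\mu=dt\,d\mu_0$ in a flow box, where $\mu_0\ge0$ is a measure on the transversal vectors over $\gamma_f$. The last identity reads $\int gp^2\,d\mu_0=0$. Thus $\mu(O)=0$ for each of our sets $O$, a contradiction. This proves the lower bound, and the upper bound is Theorem \ref{t2}. \qed

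\section{Optimality}

The upper bound on curved arcs is sharp for every arc $H\subset X^\circ$, with no perturbation or hypothesis on cylinders. By the local Weyl law, the mean of $\|u\|^2_{L^2(H)}$ over the first $n$ members of an orthonormal eigenbasis tends to $|H|/|X|$. Theorem \ref{t2} bounds each term. So $\|u\|_{L^2(H)}^2\ge|H|/(2|X|)$ for a set of eigenfunctions of positive lower density.

The constant in Theorem \ref{t1} must depend on the polygon. Let $H$ be the circle of radius $1/2$. The Dirichlet eigenfunctions of the unit disc whose caustics lie within $O(\lambda^{-2/3})$ of $H$ reach norms of order $\lambda^{1/6}$ on $H$; compare \cite[\S3]{CHT}. Each spectral projector of the disc is a limit of spectral projectors of the inscribed regular $n$-gons, with locally uniform convergence of kernels. So the best constant for the $n$-gon, which is finite for every $n$, tends to infinity with $n$.

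We do not expect the exponent $1/12$ for segments to be sharp. However, even on the square torus a uniform bound for all segments amounts to an open problem about lattice points on arcs of length $\lambda^{1/2}$ \cite{BR}. We also do not know whether Theorem \ref{t3} holds without perturbing the arc.

\end{document}
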